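\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ds}[2]{\langle #1,\,#2\rangle}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1}\ }
\newcommand{\sect}[1]{\par\bigskip\noindent{\bf #1}\par\nopagebreak\bigskip}

\begin{document}

\begin{center}
{\bf\large UNRECOGNIZABLE PRIMITIVE ELEMENTS AND}

{\bf\large AUTOMORPHIC ORBITS IN FREE SOLVABLE GROUPS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\renewcommand{\thefootnote}{}\footnotetext{{\it 2020 Mathematics
Subject Classification:} Primary 20F10, secondary 20F16, 20F28, 19B14, 19C20.}}

\begin{quotation}\small\noindent{\sc Abstract.}
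We prove that Whitehead's problem, which asks whether two given elements
lie in one automorphic orbit, is algorithmically unsolvable in every
non-abelian free solvable group of sufficiently large finite rank. If the
derived length is at least 3 and the rank is at least 4, then even
primitive elements cannot be recognized. In free metabelian groups, where
primitivity is known to be decidable, the problem is unsolvable for
elements whose Fox derivatives generate one fixed ideal. The obstruction
in that case comes from algebraic $K$-theory: we construct a finitely
generated commutative ring over which products of elementary matrices
cannot be recognized.
\end{quotation}

\sect{1. Introduction}

Write $F=F_n$ for the free group with basis $x_1,\dots,x_n$, where
$n\ge2$. Let $S_{n,l}=F/F^{(l)}$ be the free solvable group of derived
length $l$, and let $M_n=S_{n,2}$ be the free metabelian group. In each of
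these groups, the automorphic images of $x_1$ are called {\it primitive}.
{\it Whitehead's problem} for a group $G$ asks for an algorithm that
decides whether two given elements are in the same orbit of $\Aut G$.

Whitehead \cite{Wh} found such an algorithm for $F$; see \cite{Sh2} for a
recent survey. The problem is also solvable for polycyclic groups
\cite{Se}, hyperbolic groups \cite{DG} and toral relatively hyperbolic
groups \cite{KV}. Free solvable groups have solvable word and conjugacy
problems \cite{RS}. On the other hand, there is no algorithm for equations
in free metabelian groups \cite{R1}, or for subgroup membership in free
solvable groups of derived length at least 3 \cite{U2}. As far as we know,
Whitehead's problem for free solvable groups has remained open, even in
the metabelian case.

The standard invariants of an orbit come from Fox derivatives. For
$u\in F$ these lie in $\Z F$, and for $u\in S_{n,l}$ they lie in
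$\Z S_{n,l-1}$. Denote by $J(u)$ the right ideal that they generate.

\head{Definition.} (Shpilrain \cite{Sh1}.) An element $u$ is
{\it $J$-primitive} if $J(u)=J$.
\medskip

Umirbaev \cite{U1} proved that $u\in F$ is primitive exactly when
$1\in J(u)$. The same criterion holds in $M_n$, and there it gives an
algorithm for recognizing primitive elements \cite{R2}, \cite{T}. Our first
result shows that no such algorithm exists further down the derived series.

\head{Theorem 1.1.} {\it Let $n\ge4$ and $l\ge3$. There is no algorithm
that decides whether a given element $u$ of $S_{n,l}$ is primitive, and
there is none that decides whether $1\in J(u)$.}
\medskip

In $S_{2,l}$ primitivity is decidable. Indeed, the automorphisms that are
trivial modulo the commutator subgroup are inner \cite{BFM}, so the
question reduces to the conjugacy problem. Thus the recognition problem for
primitive elements is now settled for free solvable groups of every finite
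rank other than 3.

The metabelian case needs a different method. Here the derivatives belong
to the ring $P_n=\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$, whose ideals can be
compared effectively. Call a vector over $P_n$ {\it $J$-modular} if its
entries generate the ideal $J$. By theorems of Suslin \cite{Su} and
Artamonov \cite{A}, the $J$-modular vectors of a given length $m\ge3$ lie
in one orbit of $GL_m(P_n)$ when $J$ is the whole ring or the augmentation
ideal $\Delta$. These theorems are the model for \cite{Sh1}, where it is
shown that the $\Delta$-primitive elements of $F_{2m}$, and those of $M_2$,
form a single automorphic orbit, and where the question of other ideals
is raised for free groups. We show that in the commutative and metabelian
settings there are ideals for which no effective description of the orbits
is possible. The source of this is the following fact.

\head{Proposition 1.2.} {\it There are a finitely generated commutative
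ring $D$ and an integer $m\ge3$ such that no algorithm decides whether a
given matrix from $SL_m(D)$ is a product of elementary matrices.}

\head{Proposition 1.3.} {\it For every sufficiently large $n$, there are an
ideal $J$ of $P_n$ and a $J$-modular vector $c$ of length $n-1$ such that
no algorithm decides whether a given $J$-modular vector belongs to the
orbit $c\cdot GL_{n-1}(P_n)$.}
\medskip

This leads to our second main result.

\head{Theorem 1.4.} {\it There is a number $n_0\ge4$ with the following
property. For every $n\ge n_0$, there are an ideal $J$ of $P_n$ and a
$J$-primitive element $u\in M_n'$ such that no algorithm decides whether a
given $J$-primitive element of $M_n$ is an automorphic image of $u$.}

\head{Corollary 1.5.} {\it Let $n\ge n_0$ and $l\ge2$. Then Whitehead's
problem for $S_{n,l}$ is unsolvable. So is the conjugacy problem in
$\Aut S_{n,l}$, automorphisms being given by the images of the generators.}
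\medskip

Note that $\Aut M_n$ is finitely generated for $n\ge4$ \cite{BM}. Our
number $n_0$ depends on a Diophantine definition of a non-recursive set,
and we have not estimated it. We leave the following open.

\head{Problem.} Can one recognize primitive elements of $S_{3,l}$ for
$l\ge3$? What is the least $n$ for which Whitehead's problem for $M_n$ is
unsolvable?
\medskip

Several ingredients of the proofs have precedents. Machines were simulated
in group rings of free solvable groups by Umirbaev \cite{U2}. For
Theorem 1.1 we have to make the simulation test for the unit ideal, and we
have to fit a whole machine into two ring elements; the latter is loosely
analogous to Stafford's two-generator theorem for Weyl algebras \cite{St}.
The passage from Diophantine equations to linear differential equations
through Euler operators is known; see \cite{Ad}, \cite{AP}. The ring $Y$ in
the proof of Proposition 1.2 is a variant of examples of Reiffen \cite{Re}
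and Gabber (see \cite{MuS}) in which a non-zero nilpotent element has zero
differential. Finally, the use of $K_1$ of a quotient ring to tell
generating systems apart is familiar from the work of Lustig and Moriah
\cite{LM} on Nielsen equivalence.

\sect{2. Preliminaries}

Throughout, $\cS$ is a fixed recursively enumerable, non-recursive set of
non-negative integers with $0\in\cS$. In each reduction, the objects that
do not depend on the input $N$ are fixed finite data. Those that depend on
$N$ are given by formulas or can be found by exhaustive search.

We put ${}^{g}a=gag^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$. Let $l\ge2$,
$G=S_{n,l}$ and $H=S_{n,l-1}$, and let $u\mapsto\bar u$ be the natural map
$G\to H$. The left Fox derivatives \cite{Fox} of $u\in G$ form a row
$\nabla u=(d_1(u),\dots,d_n(u))$ over $\Z H$. It is determined by the rules
$\nabla(uv)=\nabla u+\bar u\,\nabla v$ and $\nabla x_i=\varepsilon_i$,
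where $\varepsilon_i$ is the $i$th standard row. Let $\xi$ be the column
$(x_1-1,\dots,x_n-1)^{\top}$. The first lemma describes the Magnus
embedding; see \cite{RS}.

\head{Lemma 2.1.} {\it The map $u\mapsto(\bar u,\nabla u)$ is a bijection
from $G$ onto the set of pairs $(h,a)\in H\times(\Z H)^n$ with
$a\xi=h-1$.}
\medskip

An endomorphism $\phi$ of $G$ induces an endomorphism $\bar\phi$ of $\Z H$.
If $J_\phi$ is the matrix with rows $\nabla\phi(x_i)$, then the chain rule
reads
\begin{equation}\label{chain}
\nabla\phi(u)=\bar\phi(\nabla u)\,J_\phi .
\end{equation}
The next lemma is also standard (cf.\ \cite{B}).

\head{Lemma 2.2.} {\it {\bf (i)} If $\phi\in\Aut G$, then $J_\phi$ is
invertible and $J(\phi(u))=\bar\phi(J(u))$. In particular, $1\in J(u)$ for
every primitive $u$.

\noindent{\bf (ii)} If $T\in GL_n(\Z H)$ and $T\xi=\xi$, then $T=J_\phi$
for an automorphism $\phi$ with $\bar\phi=\mathrm{id}$. This applies to
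$T=1+vw$ whenever $v$ is a column and $w$ is a row with $w\xi=0$ and
$wv=0$.}

\head{Proof.} By (\ref{chain}), $\bar\phi(J_{\phi^{-1}})$ is a two-sided
inverse of $J_\phi$, and (i) follows. In (ii), the rows of $T$ and of
$T^{-1}$ define, by Lemma 2.1, two endomorphisms that induce the identity on
$H$. They are mutually inverse by (\ref{chain}) and Lemma 2.1. Finally,
$(1+vw)^{-1}=1-vw$. \hfill$\Box$
\medskip

For a commutative ring $\Lambda$, let $E_m(\Lambda)$ be the group generated
by the elementary $m\times m$ matrices, and let $E(\Lambda)$ be the union of
these groups. Recall \cite{Mi} that $K_1(\Lambda)=GL(\Lambda)/E(\Lambda)$,
and that $K_2(\Lambda)$ is the (abelian) kernel of the map from the
Steinberg group $St(\Lambda)$, with generators $x_{ij}(a)$, onto
$E(\Lambda)$. If $1-ab$ is a unit, there is a {\it Dennis--Stein symbol}
$\ds ab\in K_2(\Lambda)$. It is a fixed word in generators $x_{12}(\cdot)$,
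$x_{21}(\cdot)$ whose arguments are polynomials in $a,b,(1-ab)^{-1}$. With
the conventions of \cite[III.5.11]{We},
\begin{align}
\ds ab&=\ds ba^{-1},\tag{D1}\\
\ds ab\ds ac&=\ds a{b+c-abc},\tag{D2}\\
\ds a{bc}&=\ds{ab}c\ds{ac}b.\tag{D3}
\end{align}
We collect the results from $K$-theory that we use. They are not needed for
Theorem 1.1.

\head{Lemma 2.3.} {\it {\bf (i)} {\rm\cite{MS}} Let $I$ be a nilpotent
ideal and $\Lambda_0$ a subring with $\Lambda=\Lambda_0\oplus I$. Then
$K_2(\Lambda)=K_2(\Lambda_0)\times K_2(\Lambda,I)$. The abelian group
$K_2(\Lambda,I)$ is generated by the symbols $\ds ab$ with $a\in I$ or
$b\in I$, and the relations {\rm(D1)--(D3)} among these symbols are defining
relations.

\noindent{\bf (ii)} {\rm\cite{V}} If $\Lambda$ is Noetherian of finite Krull
dimension, then $GL_m(\Lambda)\cap E(\Lambda)=E_m(\Lambda)$ for
$m\ge\dim\Lambda+3$.

\noindent{\bf (iii)} {\rm\cite{Q}} The map
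$K_2(\Q)\to K_2(\Q[X_1,\dots,X_q])$ is an isomorphism.

\noindent{\bf (iv)} {\rm\cite{BHS}} The determinant is an isomorphism from
$K_1(P_n)$ onto the group of units of $P_n$.}
\medskip

The last lemma supplies the unsolvable problem for the metabelian case. We
write $\dd$ for the exterior differential and $\Lambda_\Q$ for
$\Lambda\otimes\Q$.

\head{Lemma 2.4.} {\it There are a polynomial ring $R=\Z[t_0,\dots,t_r]$
with $r\ge1$, a matrix $\pi$ over $R$ with $k$ columns, and a column
$\beta\in R^k$ such that the system of equations between 1-forms
\begin{equation}\label{pfaff}
\pi\,\dd f=\pi\beta\,t_0^N\,\dd t_1
\end{equation}
has a solution $f\in R^k$ if $N\in\cS$, and has no solution $f\in R_\Q^k$ if
$N\notin\cS$.}

\head{Proof.} By Matiyasevich's theorem \cite{Ma}, there is an integer
polynomial $Q$ such that $N\in\cS$ if and only if $Q(N,m_1,\dots,m_r)=0$
for some integers $m_i\ge0$. Put $\partial_i=\partial/\partial t_i$. The
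operator
$$Q(t_0\partial_0,\dots,t_r\partial_r)=\sum_{|\alpha|\le e}c_\alpha
\partial^\alpha,\qquad c_\alpha\in R,$$
multiplies each monomial by the value of $Q$ at its exponent vector.
Consider the following system in unknown polynomials $u_\alpha$
($|\alpha|\le e$) and $v_1,\dots,v_r$, where $\alpha+1_i$ is $\alpha$ with
its $i$th entry increased by one:
\begin{equation}\label{sys}
\begin{gathered}
\dd u_\alpha=\sum_{i=0}^r u_{\alpha+1_i}\,\dd t_i\quad(|\alpha|<e),\qquad
\sum_\alpha c_\alpha u_\alpha\,\dd t_1=0,\\
\Big(u_0-\sum_{i=1}^r(t_i-1)v_i\Big)\dd t_1=t_0^N\,\dd t_1 .
\end{gathered}
\end{equation}
It is solvable exactly when the operator kills some $u_0$ with
$u_0(t_0,1,\dots,1)=t_0^N$. If $N\in\cS$, then
$u_0=t_0^Nt_1^{m_1}\cdots t_r^{m_r}$ gives a solution over $\Z$. Conversely,
in a solution over $\Q$, some monomial of $u_0$ has degree $N$ in $t_0$. Its
exponent vector is a zero of $Q$, so $N\in\cS$.

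It remains to remove the undifferentiated unknowns. For each unknown $u$ of
(\ref{sys}), introduce new unknowns $h$, $h_i$, $h_{ij}$
($0\le i\le j\le r$) and equations
\begin{equation}\label{gadget}
\dd h_{ij}=t_i\,\dd h_j+t_j\,\dd h_i-t_it_j\,\dd h .
\end{equation}
In (\ref{sys}), replace $\dd u$ by $\dd h$, and replace $u\,\dd t_i$ by
$\eta_i=\dd h_i-t_i\,\dd h$. A solution of the old system gives one of the
new system, namely $h=u$, $h_i=t_iu$, $h_{ij}=t_it_ju$.

Conversely, take a solution of the new system over $\Q$. Applying $\dd$ to
(\ref{gadget}) gives $\dd t_i\wedge\eta_j+\dd t_j\wedge\eta_i=0$. The case
$i=j$ shows that $\eta_i$ is a multiple of $\dd t_i$. The case $i\ne j$ then
shows that $\eta_i=u\,\dd t_i$ with one polynomial $u$ for all $i$. Since
$\dd u\wedge\dd t_i=\dd\eta_i=\dd h\wedge\dd t_i$ for $i=0,1$, we also have
$\dd u=\dd h$. Thus we recover a solution of (\ref{sys}).

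The new system has the form $\pi\,\dd f=\varepsilon\,t_0^N\dd t_1$, where
$\varepsilon$ is a standard basis column and $\pi$ does not depend on $N$.
As $0\in\cS$, it has a solution $f\in R^k$ for $N=0$. Hence
$\varepsilon=\pi\beta$ with $\beta=\partial_1f$. \hfill$\Box$

\sect{3. Proofs}

\noindent{\bf Proof of Theorem 1.1.} We construct a computable sequence
$u_N\in G=S_{n,l}$ such that $u_N$ is primitive for $N\in\cS$, while
$1\notin J(u_N)$ for $N\notin\cS$. By Lemma 2.2(i), this proves both
assertions.

\step{(1) Variables in $\Z H$.} Let $p$ be a word in $x_1,x_2$ that lies in
$F_2^{(l-2)}$ but not in $F_2^{(l-1)}$. Since $F_2$ is a retract of $F$, the
word $p$ represents a non-trivial element of the abelian normal subgroup
$H^{(l-2)}$ of $H$. By Lemma 2.1, this subgroup embeds in a free module over
$\Z S_{n,l-2}$, which is a domain. Hence the conjugates ${}^gp$,
$g\in S_{n,l-2}$, form a basis of a free abelian normal subgroup $A$ of $H$.
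We call the elements
$$y_g={}^gp-1\in\Z A\qquad(g\in S_{n,l-2})$$
{\it variables}, and we write $y=p-1$. Thus $\Z A$ is the Laurent polynomial
ring in the elements $1+y_g$, and ${}^hy_g=y_{hg}$. Since $l\ge3$, the
exponent sums of the index $g$ are well defined.

Put $s=x_3$, $t=x_4$, $U=\langle s,t\rangle\le H$ and $W=AU$. The natural
retraction of $H$ onto $U$ kills $A$, so $W=A\rtimes U$. The {\it height} of
a group element $g$, and of the variable $y_g$, is the exponent sum of $s$
in $g$.

\step{(2) Three rows and a column.} For $g\in F$, the commutator
$[{}^gp,p]$ is trivial in $H$, and the product rule gives
\begin{equation}\label{rg}
\nabla[{}^gp,p]=y\,y_g\,\nabla g+(y_g-y\,g)\,\nabla p .
\end{equation}
Fix an integer $m$ greater than the length of $p$. Let $w_0,w_3,w_4$ be the
rows (\ref{rg}) for $g=x_1^{2m}$, $g=x_3$ and $g=x_4$, respectively. Each of
them annihilates $\xi$. Only the first two entries of $\nabla p$ and of
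$w_0$ can be non-zero.

Let $\gamma$ be the product of the variables $y_{h^{-1}}$ over all $h$ in
the support of $d_1(p)$. Since $h\,y_{h^{-1}}=y\,h$, we have
$d_1(p)\gamma=y\delta$ for some $\delta\in\Z H$. Define the column
$$v=\big(\gamma-(x_1-1)\delta,\ -(x_2-1)\delta,\ 0,\dots,0\big)^{\top}
\,x_1^{-m}.$$
From $(\nabla p)\xi=y$ we get $(\nabla p)v=0$, and therefore $w_3v=w_4v=0$.
From $w_0\xi=0$ we get, with $g=x_1^{2m}$,
$$\theta:=w_0v=\Big(y\,y_g(1+x_1+\dots+x_1^{2m-1})+(y_g-y\,g)\,d_1(p)\Big)
\gamma\,x_1^{-m}.$$
By the choice of $m$, no element in the support of $(y_g-yg)d_1(p)$ has
exponent sum $m$ in $x_1$. Consequently,
\begin{equation}\label{theta}
\theta=\omega+\sum_{h\in T}n_hh,\qquad n_h\in\Z,
\end{equation}
where $\omega=y\,y_g\cdot{}^{x_1^m}\gamma$ is a product of variables, and
$T\subset H$ is a finite set of elements with non-zero exponent sum in
$x_1$.

\step{(3) The machine.} Take a deterministic Turing machine that halts on
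input $N$ exactly when $N\in\cS$. Let $\Sigma$ be its tape alphabet, with
blank $\flat$, and let $q_*$ be its halting state. For every state
$q\ne q_*$ and every $c\in\Sigma$ there is one instruction
$(q,c)\to(q',c',\epsilon)$, where $\epsilon=\pm1$ is the move of the head.
We add end markers $\rhd,\lhd$ and an auxiliary symbol $z$.

Identify the states, the elements of $\Sigma$, the markers and $z$ with
distinct variables $y_{x_2^j}$. Choose these $j$ positive and larger than
the exponent sum in $x_2$ of the index of any factor of $\omega$. The
$U$-conjugates of the chosen variables will be called {\it active}, and all
other variables {\it inert}. The $U$-conjugates of $z$ will be called
{\it $z$-variables}. Note that $y$, $y_s$, $y_t$ and the factors of $\omega$
are inert, and so is every variable whose index has non-zero exponent sum in
$x_1$. In this proof, a {\it monomial} is a product of active variables.

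A {\it configuration} is a monomial
$$q\cdot\prod_{i=i_0}^{i_1}{}^{t^i}c_i,\qquad i_0\le0\le i_1,\quad i_0<i_1,$$
where $q$ is a state, $c_{i_0}=\rhd$, $c_{i_1}=\lhd$, and the other $c_i$ are
in $\Sigma$. The head is always at cell 0. When it meets a marker, a separate
step extends the tape by a blank. Let $R_1,\dots,R_k$ be the list consisting
of $q_*$ and of the elements
$$q\,c-q'\cdot{}^{t^{-\epsilon}}c'\cdot t^{-\epsilon},\qquad
q\,{\lhd}-q\,\flat\cdot{}^{t}{\lhd},\qquad
q\,{\rhd}-q\,\flat\cdot{}^{t^{-1}}{\rhd},$$
for all instructions and all states $q\ne q_*$. Each $R_i\ne q_*$ has the
form $\alpha-\beta t^e$, with monomials $\alpha,\beta$ and $|e|\le1$.
Inspection of the three types shows the following.
\begin{quote}
(M) For a monomial $w$, the monomial $\alpha w$ is a configuration if and
only if $\beta\cdot{}^{t^e}w$ is one. In that case the second is the
successor of the first. Every step of the machine arises in this way.
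\end{quote}
Call a configuration {\it non-halting} if the computation starting from it
never reaches the state $q_*$. Since the machine is deterministic, a
configuration with state $q\ne q_*$ is non-halting if and only if its
successor is. Let $\mu_N$ be the initial configuration for the input $N$. By
(M) and induction on the length of the computation,
\begin{equation}\label{halt}
\mu_N\in R_1\Z W+\dots+R_k\Z W\qquad\hbox{for }N\in\cS .
\end{equation}

\step{(4) Fitting the machine into two elements.} Put
$\Gamma=\Z A\,t^{-1}+\Z A+\Z A\,t$, so that $R_i\in\Gamma$. For a product of
variables $\alpha$, put
$\alpha^\#={}^{t^{-1}}\alpha\cdot\alpha\cdot{}^t\alpha$. Then
\begin{equation}\label{sharp}
\Gamma\alpha^\#\subseteq\alpha\Gamma,\qquad
\alpha^\#\Gamma\subseteq\Gamma\alpha .
\end{equation}
Define the following products of variables, for $1\le i\le k$:
$$\zeta=z\,y\,y_s,\qquad
\pi_i=\prod_{(j,h)\ne(i,1)}{}^{(s^jh)^{-1}}(\zeta^\#),\qquad
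\kappa_i={}^{s^i}(\omega\pi_i),\qquad
K=\kappa_1^\#\cdots\kappa_k^\# .$$
Here $(j,h)$ ranges over $\{1,\dots,k\}\times(T\cup\{1\})$. The factors with
$h\in T$ consist of inert variables. Those with $h=1$ contribute to
$\kappa_i$ inert variables and $z$-variables of height $i-j$, where
$0<|i-j|<k$. Thus:
\begin{quote}
(K) Every active factor of $\kappa_i$ or of $K$ is a $z$-variable whose
height is not divisible by $k$.
\end{quote}
By (\ref{sharp}), we can write $KR_i=\rho_i\kappa_i$ with $\rho_i\in\Gamma$.
Put
$$b=\rho_1s+\rho_2s^2+\dots+\rho_ks^k,\qquad f_N=K\mu_N\,s^k .$$
Expand $b\,\theta\,\pi_is^{-i}$ using (\ref{theta}). There is one term for
each pair $(j,h)$, with $h=1$ standing for $\omega$. If $(j,h)\ne(i,1)$, then
${}^{s^jh}\pi_i$ is divisible by $\zeta^\#$, so that term lies in
$\rho_j\zeta^\#\Z H\subseteq\zeta\,\Z H$. The remaining term is
$\rho_is^i\omega\pi_is^{-i}=\rho_i\kappa_i=KR_i$. Hence
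$KR_i\in\zeta\,\Z H+b\,\theta\,\Z H$, and (\ref{halt}) gives
\begin{equation}\label{yes}
f_N\in\zeta\,\Z H+b\,\theta\,\Z H\qquad\hbox{for }N\in\cS .
\end{equation}

\step{(5) The elements $u_N$, and the case $N\in\cS$.} By Lemma 2.1, there
are elements $u,u_N\in G$, all with image $x_4$ in $H$, such that
$$\nabla u=\varepsilon_4+z\,w_3+b\,w_0,\qquad
\nabla u_N=\nabla u-f_N\,w_4 .$$
The fourth entry of $zw_3+bw_0$ is zero. So Lemma 2.2(ii) applies to the
matrix $1+\varepsilon_4^{\top}(zw_3+bw_0)$ and gives an automorphism taking
$x_4$ to $u$. Thus $u$ is primitive.

Let $N\in\cS$. By (\ref{yes}), $f_N=\zeta a_1+b\,\theta a_2$ with
$a_1,a_2\in\Z H$. We have $(\nabla u)\varepsilon_3^{\top}=\zeta$ and
$(\nabla u)v=b\,\theta$. Therefore the column
$v'=\varepsilon_3^{\top}a_1+va_2$ satisfies $(\nabla u)v'=f_N$, and also
$w_4v'=0$. By Lemma 2.2(ii) and (\ref{chain}), the matrix $1-v'w_4$ defines
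an automorphism taking $u$ to $u_N$. Hence $u_N$ is primitive.

\step{(6) A linear functional.} For $a\in\Z A$, let $\hat a$ be obtained by
substituting 1 for every inert variable and expanding the result as a power
series over $\Q$ in the active variables. This is a $U$-equivariant ring
homomorphism, and each $\hat a$ involves finitely many variables.

Let $\cL$ be the set of all monomials
$$\prod_{i=0}^{r-1}{}^{g_i}(\hat K\nu_i),$$
where $r\ge0$, the element $g_i\in U$ has height $ki$, and each $\nu_i$ is a
non-halting configuration. One may picture a stack of tapes, with one
non-halting computation on each. Put $\cL^+={}^{s^k}\cL$. Both $\cL$ and
$\cL^+$ are invariant under conjugation by $t^{\pm1}$.

If the $z$-variables are deleted from an element of $\cL$, the result is
square-free, and its part of height $ki$ is ${}^{g_i}\nu_i$. This part
contains exactly one conjugate of a state. That conjugate determines the
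image of $g_i$ in $S_{n,l-2}$, and hence determines
${}^{g_i}(\hat K\nu_i)$. We draw two conclusions. First, only finitely many
elements of $\cL$ can be written in a given finite set of variables. Second,
for a monomial $w$, let $w^\circ$ be the product of its factors of height 0
other than $z$-variables. Then:
\begin{quote}
(L) If a monomial $w$ is divisible by a state $q$, then $w\in\cL$ if and only
if $w^\circ$ is a non-halting configuration and $w\in\hat Kw^\circ\cL^+$.
\end{quote}

Define an additive map $\chi:\Z W\to\Q$ by letting $\chi(ag)$, for $a\in\Z A$
and $g\in U$, be the sum of the coefficients in $\hat a$ of the monomials
from $\cL$. This sum is finite. Put
$$I=\{x\in\Z W:\ \chi(x\,\Z W)=0\}.$$
This is a right ideal. It is proper, because $1\in\cL$ and so $\chi(1)=1$. It
contains the two-sided ideal generated by all $y_g-1$ with $y_g$ inert. For
products of variables $\alpha,\beta$ and for $g\in U$, the definition of
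$\chi$ gives two tests:
\begin{quote}
$\alpha\in I$, provided that $\hat\alpha$ divides no element of $\cL$;

$\alpha-\beta g\in I$, provided that
$\hat\alpha w\in\cL\Longleftrightarrow\hat\beta\cdot{}^gw\in\cL$ for all
monomials $w$.
\end{quote}

The second test gives $t-1\in I$. By (K), no element of $\cL$ contains a
$z$-variable of height 0, so $z\in I$. We claim that $\rho_i\in I$ for all
$i$, and hence $b\in I$. If $R_i=q_*$, then $\rho_i$ is divisible by $q_*$,
and the first test applies. If $R_i=\alpha-\beta t^e$, then
$$\rho_i=(K/\kappa_i)\,\alpha-(K/{}^{t^e}\kappa_i)\,\beta\,t^e .$$
Given a monomial $w$, write $w/\hat\kappa_i=w^\circ w'$, where $w'$ may have
negative exponents on $z$-variables. The two monomials to be compared are
$$\hat K\cdot\alpha w^\circ\cdot w'\qquad\hbox{and}\qquad
\hat K\cdot\beta\,{}^{t^e}w^\circ\cdot{}^{t^e}w' .$$
By (L), the first is in $\cL$ if and only if $\alpha w^\circ$ is a
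non-halting configuration and $w'\in\cL^+$. The second is in $\cL$ if and
only if $\beta\,{}^{t^e}w^\circ$ is a non-halting configuration and
${}^{t^e}w'\in\cL^+$. These conditions are equivalent by (M), which proves
the claim.

\step{(7) The case $N\notin\cS$.} Now $\mu_N$ is non-halting. We check that
$1-f_N\in I$, that is, that a monomial $w$ belongs to $\cL$ if and only if
$w_1=\hat K\mu_N\cdot{}^{s^k}w$ does. If $w\in\cL$, then $w_1\in\cL$ by
definition. Suppose that $w_1\in\cL$. By (L), $w_1^\circ$ is a configuration
divisible by $\mu_N$. It has the same end markers as $\mu_N$, so it equals
$\mu_N$. Then (L) gives ${}^{s^k}w\in\cL^+$, so $w\in\cL$.

Since $y$ and $y_t$ are inert, and since $1-f_N$ and $1-t$ lie in $I$, we
obtain
$$1-f_N\,y\,y_t\in I,\qquad
f_N(y_t-y\,t)\equiv f_N(1-t)\equiv1-t\equiv0\pmod I .$$
By (\ref{rg}),
$$\nabla u_N=z\,w_3+b\,w_0+(1-f_N\,y\,y_t)\,\varepsilon_4
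-f_N(y_t-y\,t)\,\nabla p .$$
Therefore $J(u_N)\subseteq I\,\Z H$. As $\Z H$ is a free left $\Z W$-module
on a set of coset representatives, $I\,\Z H\cap\Z W=I$. Hence
$1\notin J(u_N)$. \hfill$\Box$

\head{Proof of Proposition 1.2.} Let $R$, $\pi$, $\beta$ and $k$ be as in
Lemma 2.4. We first turn the system (\ref{pfaff}) into an element of $K_2$ of
a ring, and then pass from $K_2$ to $K_1$.

\step{(1) The ring $C$.} Let $Y$ be the quotient of
$\Z[y_1,z_1,\dots,y_k,z_k]$ by all monomials of degree 6 and by the relations
$$y_j^4=y_jz_j^2,\qquad z_j^4=y_j^2z_j\qquad(1\le j\le k).$$
In $Y$ we have $y_j^5=y_j^2z_j^2=z_j^5$. Call this element $e_j$; it is
annihilated by all the generators $y_i,z_i$. Let $\lambda_j$ assign to a
polynomial the sum of its coefficients at $y_j^5$, $y_j^2z_j^2$ and $z_j^5$.
For a monomial $\mu$, one of $\mu y_i^4$, $\mu y_iz_i^2$ is among these three
only if $i=j$ and $\mu=y_j$, and then both are. The other relation is
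symmetric. So $\lambda_j$ is well defined on $Y$, and
$\lambda_j(e_i)=\delta_{ij}$.

The set $L=\{\sum f_je_j:\ f\in R^k,\ \pi f=0\}$ is an ideal of $R\otimes Y$.
Put $C=(R\otimes Y)/L$. Then $C=R\oplus I$, where $I$ is the nilpotent ideal
generated by the $y_j,z_j$. Let $V\subseteq I$ be the image of $\sum Re_j$,
so that $VI=0$. Define
$$v=\sum_j\beta_je_j\in V,\qquad \kappa_N=\ds{v\,t_0^N}{t_1}\in K_2(C).$$

\step{(2) If $N\in\cS$, then $\kappa_N=1$.} Since $V^2=0$, relations (D1) and
(D2) show that $w\mapsto\ds wa$ and $w\mapsto\ds aw$ are homomorphisms on $V$
for each $a\in C$. By (D3), $\ds w{ab}=1$ for $w\in V$ and $a,b\in I$. As $V$
is additively generated by the products $fy_j^4\cdot y_j$ with $f\in R$, it
follows that $\ds w{w'}=1$ for all $w,w'\in V$. Using (D2) twice, we get for
$w\in V$ and $a,b\in C$
$$\ds wa\ds wb=\ds w{a+b-wab}=\ds w{a+b}\ds w{-wab}=\ds w{a+b}.$$
Together with the Leibniz rule (D3), this yields
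\begin{equation}\label{leib}
\ds wf=\prod_{i=0}^r\ds{w\,\partial_if}{t_i}\qquad(w\in V,\ f\in R).
\end{equation}

Next we show that $\sigma=\ds f{e_j}$ is trivial for every $f\in R$. Put
$\sigma_1=\ds{fy_j^4}{y_j}$ and $\sigma_2=\ds{fz_j^4}{z_j}$. Applying (D3)
repeatedly to the three expressions for $e_j$, and using the relations of
$Y$, we find
$$\sigma=\sigma_1^5=\sigma_2^5=\sigma_1^2\sigma_2^2 .$$
Hence $\sigma^5=\sigma_1^{10}\sigma_2^{10}=\sigma^4$, and $\sigma=1$.

Now let $f\in R^k$ solve (\ref{pfaff}). By the definition of $L$, the element
$\sum_je_j\,\partial_if_j$ of $C$ equals $v\,t_0^N$ for $i=1$, and is zero
for $i\ne1$. So (\ref{leib}) gives $\kappa_N=\prod_j\ds{e_j}{f_j}=1$.

\step{(3) If $N\notin\cS$, then $\kappa_N$ has infinite order in
$K_2(C_\Q,I_\Q)$.} We use the logarithm of Maazen and Stienstra \cite{MS}.
Put $\ell(X)=-\log(1-X)/X=\sum_{i\ge1}X^{i-1}/i$, and let $\Omega$ denote
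K\"ahler differentials over $\Q$. The assignment
$$\ds ab\longmapsto\ell(ab)\,a\,\dd b\in\Omega_{C_\Q}/\dd C_\Q$$
respects (D1), because $\ell(ab)\,\dd(ab)$ is exact. It respects (D3) by the
Leibniz rule. The form $\ell(ab)\,a\,\dd b$ is congruent to
$-\ell(ab)\,b\,\dd a$, so (D2) follows from the formal identity
$$b\,\ell(ab)+c\,\ell(ac)=(b+c-abc)\,\ell\big(a(b+c-abc)\big).$$
By Lemma 2.3(i), we obtain a homomorphism on $K_2(C_\Q,I_\Q)$. It takes
$\kappa_N$ to the class of $v\,t_0^N\dd t_1$. The target is a vector space
over $\Q$, so it is enough to show that this class is non-zero.

The target is the quotient of
$$\Omega_{R_\Q\otimes Y}=(\Omega_{R_\Q}\otimes Y_\Q)\oplus
(R_\Q\otimes\Omega_{Y_\Q})$$
by the exact forms and by $L\cdot\Omega_{R_\Q\otimes Y}$. Project to the
first summand, apply $\lambda=(\lambda_1,\dots,\lambda_k)^{\top}$, and
multiply by $\pi$. This map kills $L\cdot\Omega_{R_\Q\otimes Y}$, takes
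$\dd h$ to $\pi\,\dd\lambda(h)$, and takes $\sum\beta_je_j\,t_0^N\dd t_1$ to
$\pi\beta\,t_0^N\dd t_1$. If our class were zero, then (\ref{pfaff}) would
have a solution $\lambda(h)\in R_\Q^k$, contrary to Lemma 2.4.

\step{(4) Passing to matrices.} This step spells out the Mayer--Vietoris
boundary map of \cite[\S6]{Mi}. Write $C=B/\mathfrak a$, where $B$ is a
polynomial ring over $\Z$ in finitely many variables, and put
$$D_0=\{(b,b')\in B\times B:\ b\equiv b'\bmod\mathfrak a\}.$$
This ring is a finite module over the diagonal copy of $B$, so it is finitely
generated. Fix $m\ge\dim D_0+3$. Lifting the arguments in the word that
defines $\kappa_N$, we obtain $\tilde\kappa_N\in St(B)$. Its image
$h_N\in E_m(B)$ is congruent to 1 modulo $\mathfrak a$. Put
$g_N=(h_N,1)\in SL_m(D_0)$.

Let $N\in\cS$. Then $\tilde\kappa_N$ is in the kernel of $St(B)\to St(C)$,
which is the normal closure of the $x_{ij}(a)$, $a\in\mathfrak a$. So $h_N$
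is a product of matrices $\gamma\,e_{ij}(a)\gamma^{-1}$, where
$\gamma\in E(B)$, $a\in\mathfrak a$, and $e_{ij}(a)$ is elementary. Then
$g_N$ is the product of the matrices
$(\gamma,\gamma)\,e_{ij}((a,0))\,(\gamma,\gamma)^{-1}\in E(D_0)$. By
Lemma 2.3(ii), $g_N\in E_m(D_0)$.

Let $N\notin\cS$, and suppose that $g_N^e\in E(D_0)$ for some $e\ge1$. Lift
$g_N^e$ to $St(D_0)$ and take the two projections of this lift to $St(B)$.
They lie in $\tilde\kappa_N^eK_2(B)$ and in $K_2(B)$, and they have the same
image in $St(C)$. Hence $\kappa_N^e$ comes from $K_2(B)$. By
Lemma 2.3(iii), its image in $K_2(C_\Q)$ comes from $K_2(\Q)$, and so lies in
the factor $K_2(R_\Q)$. It also lies in the complementary factor
$K_2(C_\Q,I_\Q)$, so it is trivial. This contradicts step (3). Thus $g_N$ has
infinite order in $K_1(D_0)$.

\step{(5) Adjoining units.} The proposition is already proved with $D_0$ in
place of $D$, but later we need a ring generated by units. Let
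$a_1=1,a_2,\dots,a_q$ generate $D_0$, and put
$$D=D_0[X_1,\dots,X_q]/(X_i^2-a_iX_i+1:\ 1\le i\le q).$$
The $X_i$ are units with $X_i+X_i^{-1}=a_i$, so $D$ is generated by the
$X_i^{\pm1}$. Moreover, $X_1-1=X_1^2$ is a unit. Since $D$ is free of rank
$2^q$ over $D_0$, the map $K_1(D_0)\to K_1(D)$ followed by restriction of
scalars raises every class to the power $2^q$. Therefore
\begin{equation}\label{gN}
g_N\in E_m(D)\ \hbox{ for }N\in\cS,\qquad
[g_N]\ne1\hbox{ in }K_1(D)\ \hbox{ for }N\notin\cS .
\end{equation}
This finishes the proof. \hfill$\Box$

\head{Proof of Proposition 1.3.} We keep $D$, $m$, $q$ and $g_N$. Let
$n\ge q+4$ and $P=P_n$. Map $P$ onto $D$ by sending $x_i$ to $X_i$ for
$i\le q$, and to 1 for $i>q$. The element $\tau=x_1-1$ goes to a unit, so the
map extends to $P[1/\tau]$.

Let $P_*=P_{q+2}\subset P$, and let $\mathfrak b$ be the kernel of
$P_*\to D$. Choose generators $b_1,\dots,b_r$ of $\mathfrak b$ that include
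$x_{q+1}-1$ and $x_{q+2}-1$, and put $b=(b_1,\dots,b_r)^{\top}$. The $b_i$
have no common divisor in the factorial ring $P_*$. Hence the matrix $\Phi$
with rows $b_j\varepsilon_i-b_i\varepsilon_j$ ($i<j$) has kernel $P_*b$.
From now on, let
$$n\ge n_0:=\max(q+4,\ m+2mr+2).$$

\step{(1) The vector $c$.} Let $\Psi$ be the block diagonal matrix made of
the identity matrix of size $m$, then $2m$ copies of $\Phi$, and then an
identity matrix that brings the number of columns to $n-1$. Say it has $e+1$
rows. Put $\alpha=x_{n-1}-1$, $\beta=x_n-1$, and
$$c=(\alpha^e,\alpha^{e-1}\beta,\dots,\beta^e)\,\Psi .$$
This vector has the following property.
\begin{quote}
(Z) If a column $w$ over $P[1/\tau]$ satisfies $cw=0$, then $w$ maps to zero
over $D$.
\end{quote}
Indeed, $P[1/\tau]$ is flat over the polynomial ring $P_*[\alpha,\beta]$, so
we may assume that $w$ is defined over the latter. The entries of $c$ are
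homogeneous of degree $e$ in $\alpha,\beta$. Hence the part $w_0$ of $w$ of
degree zero satisfies $cw_0=0$, which means that $\Psi w_0=0$. So the entries
of $w_0$ are in $\mathfrak b$. Since $\alpha$ and $\beta$ map to zero, (Z)
follows.

Split $c=(c_1,c_2,c_3,c_4)$ into blocks, the first three having lengths $m$,
$mr$, $mr$. Let $\mathbf B$ be the $mr\times m$ block diagonal matrix made of
$m$ copies of $b$. Then $c_2\mathbf B=c_3\mathbf B=0$, and every $m\times m$
matrix with entries in $\mathfrak b$ is a left multiple of $\mathbf B$.

\step{(2) The vectors $c^{(N)}$.} The ideals $\mathfrak b$ and $\tau^2P_*$
are comaximal, so their intersection is $\tau^2\mathfrak b$. Lift $g_N$ and
$g_N^{-1}$ to matrices $A$ and $A'$ over $P_*$ that are congruent to 1 modulo
$\tau^2$. Then $AA'+Z\mathbf B=1$ for some matrix $Z\equiv0\pmod\tau$. Put
$$c^{(N)}=(c_1A,\ c_2+c_1Z,\ c_3,\ c_4)=c\,W_N .$$
Here $W_N$ is block triangular with diagonal blocks $A,1,1,1$, and
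$W_N\equiv1\pmod\tau$. Since
\begin{equation}\label{c1}
c_1=(c_1A)A'+(c_2+c_1Z)\mathbf B,
\end{equation}
the entries of $c^{(N)}$ generate the same ideal $\mathfrak c$ as the entries
of $c$.

\step{(3) If $N\in\cS$, then $c^{(N)}=cU$ for some $U\in GL_{n-1}(P)$ with
$U\equiv1\pmod\tau$.} By (\ref{gN}), we can lift $g_N$, one elementary factor
at a time, to a matrix $A_1\in E_m(P_*)$ congruent to 1 modulo $\tau^2$.
Then $A_1-A=\tau Z'\mathbf B$ with $Z'\equiv0\pmod\tau$. Now transform
$c^{(N)}$ by four operations.

First, add to the third block the first block times $A'Z'$ and the second
block times $\mathbf BZ'$. By (\ref{c1}), the third block becomes
$c_3+c_1Z'$. Second, add the third block times $\tau\mathbf B$ to the first
block, which becomes $c_1A_1$. Third, multiply the first block by $A_1^{-1}$.
Finally, subtract the first block times $Z$ from the second block, and the
first block times $Z'$ from the third. The result is $c$. Each operation is
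right multiplication by an invertible matrix congruent to 1 modulo $\tau$.

\step{(4) If $c^{(N)}=cU$, where $U\in GL_{n-1}(P[1/\tau])$ and the class of
$U$ in $K_1(P[1/\tau])$ comes from $K_1(P)$, then $N\in\cS$.} By (Z), the
matrices $U$ and $W_N$ have the same image over $D$. The class of this image
is $[g_N]$, so $[g_N]$ comes from $K_1(P)$. By Lemma 2.3(iv), it is the class
of a $1\times1$ matrix. Since $\det g_N=1$, it is trivial, and $N\in\cS$ by
(\ref{gN}).

Steps (2)--(4) prove the proposition, with $J=\mathfrak c$. \hfill$\Box$

\head{Proof of Theorem 1.4.} We keep the notation of the previous proof. Put
$\xi'=(x_2-1,\dots,x_n-1)^{\top}$, and let $\Xi$ be the $(n-1)\times n$
matrix $(-\xi'\mid\tau\cdot1)$. Then $\Xi\xi=0$. The entries of $c\,\Xi$
generate the non-zero ideal $J_0=\tau\mathfrak c+(c\xi')P$. The entries of
$c^{(N)}$ generate $\mathfrak c$, and those of $c^{(N)}-c$ lie in
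$\tau\mathfrak c$. Hence the entries of $c^{(N)}\Xi$ generate $J_0$ as well.

Let $\delta$ be the greatest common divisor of the elements of $J_0$. Choose
distinct integers $m_1,\dots,m_n>1$ that exceed the absolute values of all
coefficients of the irreducible factors of $\delta$. Put
$\rho=\prod_i(x_i-m_i)$ and $J=\rho J_0$. By Lemma 2.1, there are elements
$u,u_N\in M_n'$ with
$$\nabla u=\rho\,c\,\Xi,\qquad\nabla u_N=\rho\,c^{(N)}\Xi .$$
All of them are $J$-primitive. We show that $u_N$ is an automorphic image of
$u$ if and only if $N\in\cS$.

Let $N\in\cS$, and take $U$ as in step (3) above. The matrix
$$T=\begin{pmatrix}1&0\\ \tau^{-1}(1-U)\xi'&U\end{pmatrix}$$
belongs to $GL_n(P)$ and satisfies $T\xi=\xi$ and $\Xi T=U\Xi$. By
Lemma 2.2(ii) and (\ref{chain}), it defines an automorphism taking $u$ to
$u_N$.

Conversely, let $\phi(u)=u_N$ with $\phi\in\Aut M_n$. By Lemma 2.2(i),
$\bar\phi(J)=J$, so $\bar\phi$ fixes $\rho\delta$ up to a unit. Hence
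$\bar\phi(x_i)-m_i$ is an irreducible factor of $\rho\delta$. The units of
$P$ are the monomials with coefficient $\pm1$, so associated polynomials have
the same coefficients up to sign. By the choice of the $m_i$, the polynomial
$\bar\phi(x_i)-m_i$ is a unit times $x_i-m_i$. Comparing the terms with
coefficient $\pm m_i$, we see that this unit is 1. Thus
$\bar\phi=\mathrm{id}$.

It follows that $J_\phi\xi=\xi$ and $c\,\Xi J_\phi=c^{(N)}\Xi$. Let $V$ be
the matrix with columns $\xi,\varepsilon_2^{\top},\dots,\varepsilon_n^{\top}$.
It is invertible over $P[1/\tau]$, and
$$\Xi V=(0\mid\tau\cdot1),\qquad
V^{-1}J_\phi V=\begin{pmatrix}1&*\\0&U\end{pmatrix}$$
for some $U\in GL_{n-1}(P[1/\tau])$. Therefore $cU=c^{(N)}$. In
$K_1(P[1/\tau])$, the class of $U$ equals that of $J_\phi\in GL_n(P)$. By
step (4) above, $N\in\cS$. \hfill$\Box$

\head{Proof of Corollary 1.5.} The first assertion follows from Theorem 1.4
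for $l=2$, and from Theorem 1.1 for $l\ge3$. The group $S_{n,l}$ has trivial
center. So the inner automorphisms defined by $u$ and $v$ are conjugate in
$\Aut S_{n,l}$ exactly when $u$ and $v$ lie in one automorphic orbit. This
gives the second assertion. \hfill$\Box$

\end{document}
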